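\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\title[Ground states of the continuous resonant equation]{On the ground states of the continuous resonant equation\\ Sharp Strichartz inequalities in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hamiltonian of the continuous resonant equation is a Strichartz norm, and its ground states are Gaussians. The same is conjectured in every dimension, but the known proofs need an even exponent and stop at dimension two. We prove that in every dimension $d$, Gaussians are the only extremizers of the $L^q_tL^r_x$ Strichartz inequality for all $r$ in an interval $(2,r_d)$. At the critical exponent $q=r=2+4/d$, we prove that they are the only radial extremizers for all large $d$, and that without any symmetry they give the best constant up to a factor $1+O(d^{-2/3}\log d)$. The two exact results come with stability estimates. They rest on a sharp entropic Strichartz inequality, which we derive from the Blaschke--Santal\'o inequality.
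\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the equation}
Let $H=-\Delta+|x|^2$ on $\R^d$, and let $G=\pi^{-d/4}e^{-|x|^2/2}$ be its ground state. We write
$$
f_\theta=e^{-i\theta(H-d)/2}f,\qquad \fint=\frac1\pi\int_0^\pi d\theta .
$$
For $2<r\le 2+4/d$, the resonant part of the trapped equation $i\partial_tu=Hu+|u|^{r-2}u$ is
\begin{equation}\label{CR}\tag{CR}
i\partial_tu=\fint e^{i\theta(H-d)/2}\big(|u_\theta|^{r-2}u_\theta\big).
\end{equation}
By the Strichartz inequality the right-hand side is locally Lipschitz on $L^2$. The flow is global, and it conserves the mass and the Hamiltonian
$$
\E_r(u)=\fint\|u_\theta\|_r^r .
$$
Germain, Hani and Thomann \cite{GHT} showed that for $d=2$ and $r=4$ this is, up to a constant, the continuous resonant equation of \cite{FGH}. In that case the ground states, that is the maximizers of $\E_r$ at fixed mass, are Gaussians. We ask what they are for other values of $d$ and $r$.

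Define $q$ by $\frac2q+\frac dr=\frac d2$. The lens transform gives
\begin{equation}\label{lens}
\|e^{it\Delta}f\|_{L^q_tL^r_x(\R\times\R^d)}^q=\frac\pi2\fint\|f_\theta\|_r^q .
\end{equation}
For $\|f\|_2=1$ we therefore study
$$
J_r(f)=\frac{\|e^{it\Delta}f\|^q_{L^q_tL^r_x}}{\|e^{it\Delta}G\|^q_{L^q_tL^r_x}}=\fint\frac{\|f_\theta\|_r^q}{\|G\|_r^q}.
$$
Since $q\ge r$, we have $\E_r(f)/\E_r(G)\le J_r(f)^{r/q}$, with equality at the critical exponent $q=r=2+4/d$. Moreover $J_r=1$ on the set of Gaussians
$$
\G=\big\{g=e^{-\alpha|x|^2+b\cdot x+c}\ :\ \re\alpha>0,\ b\in\C^d,\ c\in\C,\ \|g\|_2=1\big\}.
$$
The Gaussian conjecture \cite{Fos,HZ} asserts that $J_{2+4/d}\le1$ in every dimension.

\subsection{Physical and mathematical relevance}
The question arises in several ways.
\begin{itemize}
\item The planar cubic equation \eqref{CR} governs NLS in a large box \cite{FGH}, small solutions in a harmonic trap \cite{GHT}, and modified scattering in a cigar-shaped trap \cite{HT}. Its one-dimensional analogues are studied in \cite{Fen}.
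\item The known stability theorem for \eqref{CR} under arbitrary $L^2$ perturbations \cite{FGH} comes from the variational characterization of Gaussians. It cannot be extended to other $d$ and $r$ until the ground states are identified.
\item By \eqref{lens}, the ground state energy at the critical exponent is the best constant in the inequality of Strichartz \cite{Str}. This constant also gives, to leading order, the largest space-time norm of a solution of the mass-critical NLS with small mass \cite{DMR}.
\end{itemize}

\subsection{Known results}
Foschi \cite{Fos} and Hundertmark and Zharnitsky \cite{HZ} proved that Gaussians are the extremizers for $(d,q,r)=(1,6,6)$ and $(2,4,4)$. The case $(1,8,4)$ is in \cite{BBCH,Car}. These proofs expand the norm as a multilinear form, which requires $r$ to be even and $q/r$ to be an integer.

At the critical exponent, extremizers exist in every dimension \cite{Kun,Shao}, and Gaussians are local maximizers \cite{GN}. For mixed norms some restriction on $r$ is needed: in low dimensions Gaussians are not even local maximizers when $r$ is large \cite{GNO}. To our knowledge, the extremizers were not known for any $r>2$ in any dimension $d\ge3$, even among radial functions.

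\subsection{Obtained results}

\subsubsection{The entropic endpoint}
As $r\to2$, the inequality $J_r\le1$ has a nontrivial limit. With $S(\rho)=-\int\rho\log\rho$ and $\|f\|_2=1$, it reads
$$
\int_\R\exp\Big(-\frac2d\,S\big(|e^{it\Delta}f|^2\big)\Big)dt\le\frac1{2e}.
$$
Theorem~\ref{thE} proves this, with equality only on $\G$. The left-hand side is proportional to the area of a planar set. The entropic uncertainty principle places this set inside a rotated copy of its polar body, and the Blaschke--Santal\'o inequality then bounds its area.

\subsubsection{An interval of exponents in every dimension}
For every $d\ge1$ there is $r_d>2$ such that
$$
J_r(f)\le1-c\,\dist(f,\G)^2\qquad\text{for all }2<r<r_d
$$
(Theorem~\ref{thA}). For these exponents the ground states of \eqref{CR} are the phase space translates of $G$, and they are orbitally stable in $L^2$ (Corollary~\ref{corA}).

\subsubsection{The critical exponent}
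Theorem~\ref{thC} proves the conjecture asymptotically in the dimension:
$$
1\le\sup_{\|f\|_2=1}J_{2+4/d}(f)\le1+Cd^{-2/3}\log d .
$$
Theorem~\ref{thR} proves it exactly for radial functions in all dimensions $d\ge d_0$, again with a stability estimate.

We do not prove the full conjecture: for nonradial functions and $d\ge3$, the factor above remains. The numbers $r_d$ and $d_0$ come from compactness arguments and are not explicit.

Several ingredients are classical. The uncertainty principle is due to Hirschman \cite{Hir} and Beckner \cite{Bec}, and its equality cases were studied in \cite{OP}. We give our own treatment of equality, by a tensorization argument in the spirit of Lieb \cite{Lieb90}. Polar duality has been related to uncertainty before \cite{dG}. The passage from compactness to stability follows Bianchi and Egnell \cite{BE}. Section~\ref{secC} is a variant of Stein's analytic interpolation, and Section~\ref{secR} uses the two-particle idea of \cite{HZ}.

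\subsection{Notations}
We use the following.
\begin{itemize}
\item $\widehat f(\xi)=(2\pi)^{-d/2}\int e^{-ix\cdot\xi}f\,dx$, $P=-i\nabla$, and $\mathcal H^1=\{f\in H^1:|x|f\in L^2\}$.
\item $\rho_\theta=|f_\theta|^2$, $S_\theta(f)=S(\rho_\theta)$, and $s_d=S(G^2)=\frac d2\log(\pi e)$.
\item $r=2+2\eps$ and $\kappa=q/r=2/(d\eps)$.
\item $\lambda_\eps(t)=(t^\eps-1)/\eps$ and $\Phi_\eps(z)=|z|^2\lambda_\eps(|z|^2)$, with $\lambda_0=\log$. The function $\lambda_\eps(t)$ increases in $t$ and in $\eps$.
\item $\mathsf h(\mu)=-\mu\log\mu-(1-\mu)\log(1-\mu)$.
\item Distances are measured in $L^2$. A unit function is one of $L^2$ norm $1$.
\end{itemize}
Constants may depend on $d$ in Sections 2--4. They are independent of $d$ in Sections 5 and 6.

\section{Properties and symmetries of $J_r$}

\subsection{Formulation and symmetries}
We have $G_\theta=G$, $f_{\pi/2}=\widehat f$ and $f_{\theta+\pi}(x)=f_\theta(-x)$. For a unit $f$, the density $\rho_\theta$ is the law of the observable $x\cos\theta+P\sin\theta$. Set
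$$
A(\theta)=\Big(\int\rho_\theta^{1+\eps}\Big)^\kappa,\qquad B(\theta)=\int\rho_\theta^{1+2/d}.
$$
For $0<\eps\le2/d$, a Gaussian integral, Jensen's inequality and the Strichartz inequality give
\begin{equation}\label{AB}
J_r(f)=\pi(1+\eps)^{1/\eps}\fint A,\qquad A\le B,\qquad \fint B\le C .
\end{equation}
Also $S_\theta(f)\ge-\frac d2\log B(\theta)$, so $S_\theta(f)$ is defined in $(-\infty,+\infty]$ for almost every $\theta$.

By \eqref{lens}, $J_r$ is invariant under phase rotations, translations, modulations, $L^2$ dilations, $e^{it\Delta}$ and $f\mapsto f_\theta$. We call \emph{symmetries} the elements of the group they generate. This group acts transitively on $\G$. The last three families act linearly on the pair $(x,P)$, and they generate $SL_2(\R)$.

\subsection{Analytic tools}

\begin{lemm}\label{beck}
Let $0\le\gamma\le\frac12$ and $\frac1p=\frac12+\gamma$. Then
$$
|\langle f_\theta,g\rangle|\le e^{2d\gamma^3}\big(\pi e|\sin\theta|\big)^{-d\gamma}\|f\|_p\|g\|_p .
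$$
\end{lemm}

\begin{proof}
By Mehler's formula, $f\mapsto f_\theta$ is a Fourier transform rescaled by $\sin\theta$ and composed with unimodular multipliers. Beckner's sharp Hausdorff--Young inequality \cite{Bec} gives the bound $b^d|\sin\theta|^{-d\gamma}$, with $b=(2\pi)^{-\gamma}(p^{1/p}/p'^{1/p'})^{1/2}$. Taylor expansion gives $\log b=-\gamma\log(\pi e)+\gamma^3\chi(\gamma)$, where $\chi$ is a power series with nonnegative coefficients. Finally $\chi(\frac12)=4(1-\log2)<2$.
\end{proof}

We shall use two standard compactness facts.
\begin{enumerate}[(C1)]
\item If $f_n$ is bounded in $L^2$ and $\|e^{it\Delta}f_n\|_{L^{2+4/d}_{t,x}}\ge c>0$, then, after applying symmetries and extracting a subsequence, $f_n$ has a nonzero weak limit \cite{MV,CK,BV}.
\item If $w_n\rightharpoonup0$ in $L^2$, then $w_{n,\theta}(x)\to0$ in $L^2_{loc}([0,\pi]\times\R^d)$. This follows from local smoothing and the lens transform. By the Strichartz inequality and density, $\fint\int V|w_{n,\theta}|^2\to0$ for every $V\in L^{1+d/2}([0,\pi]\times\R^d)$.
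\end{enumerate}

\section{The entropic endpoint}

\begin{theo}\label{thE}
Let $d\ge1$ and $\|f\|_2=1$. Then
$$
\pi e\fint\exp\Big(-\frac2dS_\theta(f)\Big)\le1,
$$
with equality if and only if $f\in\G$.
\end{theo}

By Jensen's inequality, it follows that
\begin{equation}\label{avgS}
\fint S_\theta(f)\ge s_d\qquad\text{for every unit }f.
\end{equation}

\subsection{A truncated uncertainty principle}
Entropy is not continuous on $L^2$, so we truncate it. For $L\ge10$ set
$$
\ell_L(t)=\max\big(-\log\log L,\ \min(L,-\log t)\big),\qquad F_L(t)=t\,\ell_L(t),\qquad S^L_\theta(f)=\int F_L(|f_\theta|^2).
$$
The function $F_L$ is Lipschitz and vanishes at $0$. Hence
\begin{equation}\label{BL}
\big|F_L(|a+b|^2)-F_L(|a|^2)-F_L(|b|^2)\big|\le C_L|a||b|,\qquad a,b\in\C.
\end{equation}
For $0<\eps\le\beta/2\le1$ we also have
\begin{equation}\label{RS}
\lambda_\eps(t)\le-\ell_L(t)+C_L\eps+\tfrac2\beta(\log L)^{-\beta/2}t^\beta .
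\end{equation}
Indeed, for $t\le\log L$ we use $t\le e^{-\ell_L(t)}$ and Taylor's formula. For $t>\log L$ we use $\ell_L(t)<0$ and $\lambda_\eps(t)\le\frac2\beta t^{\beta/2}$.

\begin{lemm}\label{trunc}
There are numbers $\delta_L$, tending to $0$ as $L\to\infty$, such that whenever $\mu=\|\psi\|_2^2\le1$,
$$
S^L_\theta(\psi)+S^L_{\theta'}(\psi)\ge\mu\big(2s_d+d\log|\sin(\theta-\theta')|\big)-2\mu\log\mu-\delta_L .
$$
\end{lemm}

\begin{proof}
Assume $\mu>0$, and let $\Lambda=\log L$ and $\nu=\min(|\psi_\theta|^2,\Lambda)$. Let $I\ge0$ be multiplication by $\log(\Lambda/\nu)$, conjugated by $f\mapsto f_\theta$; the value $+\infty$ is allowed. Define $I'$ in the same way from $\theta'$. Write $\langle\cdot\rangle$ for expectation in the state $\psi_0=\psi/\sqrt\mu$, and set
$$
X=\langle\min(I,L)\rangle+\langle\min(I',L)\rangle,\qquad M=2\log(\Lambda/\mu)+2s_d,\qquad m=M+d\log|\sin(\theta-\theta')|.
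$$
Since $\ell_L(|\psi_\theta|^2)\ge\min(\log(\Lambda/\nu),L)-\log\Lambda$, the left-hand side of the lemma is at least $\mu(X-2\log\Lambda)$. Moreover $\mu M^2\le C(1+\log\Lambda)^2$. It is thus enough to show that
\begin{equation}\label{Xm}
X\ge m-C(1+M^2)/\log L .
\end{equation}
We may assume $m>0$.

H\"older's inequality gives $\|\nu^\gamma g\|_p\le\mu^\gamma\|g\|_2$. So Lemma~\ref{beck} yields
$$
\re\langle e^{-\gamma I}\psi_0,e^{-\gamma I'}\psi_0\rangle\le e^{-\gamma m+2d\gamma^3}\le1-\gamma m+C(1+M^2)\gamma^2 .
$$
Put $U=1-e^{-\gamma I}$ and $U'=1-e^{-\gamma I'}$, so that $0\le U\le\min(\gamma I,1)$. Expanding the left-hand side, we obtain for $1/L\le\gamma\le1/2$
$$
\gamma X\ge\langle U\rangle+\langle U'\rangle\ge\gamma m-C(1+M^2)\gamma^2-\tfrac12\langle U^2\rangle-\tfrac12\langle U'^2\rangle .
$$
Divide by $\gamma^2$ and integrate over this range of $\gamma$. Since $\int_{1/L}^\infty\min(\gamma t,1)^2\gamma^{-2}d\gamma\le2\min(t,L)$, we find
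$$
X\log(L/2)\ge m\log(L/2)-C(1+M^2)-X,
$$
which implies \eqref{Xm}.
\end{proof}

Letting $L\to\infty$ gives the Hirschman--Beckner inequality: if $f$ is a unit function and $B(\theta)$, $B(\theta')$ are finite, then
\begin{equation}\label{HB}
S_\theta(f)+S_{\theta'}(f)\ge2s_d+d\log|\sin(\theta-\theta')| .
\end{equation}

\subsection{The inequality}
Write $e_\theta=(\cos\theta,\sin\theta)$.

\begin{lemm}\label{santalo}
Let $E\subset[0,\pi)$ and $N:E\to(0,\infty]$ be measurable, with $N(\theta)N(\theta')\ge|\sin(\theta-\theta')|$ on $E\times E$. Then $\fint_EN^{-2}\le1$. In case of equality, $N(\theta)=|Me_\theta|$ almost everywhere, for some $M\in SL_2(\R)$.
\end{lemm}

Here and below $\fint_E=\frac1\pi\int_Ed\theta$.

\begin{proof}
We may assume that the integral is positive. Let $K$ be the closed convex hull of the points $\pm e_\theta/N(\theta)$, $\theta\in E$. Then $|K|\ge\pi\fint_EN^{-2}$, and $|\det(v,w)|\le1$ for $v,w\in K$. So $K$ is a symmetric convex body whose rotation by $\pi/2$ lies in the polar body $K^\circ$.

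The Blaschke--Santal\'o inequality states that $|K||K^\circ|\le\pi^2$, with equality only for ellipses \cite{SR}. Hence $|K|\le\pi$. If $\fint_EN^{-2}=1$, then $K$ is an ellipse of area $\pi$ whose radial function is $1/N$ almost everywhere.
\end{proof}

By \eqref{HB}, the lemma applies to $N(\theta)=\exp((S_\theta(f)-s_d)/d)$ on $E=\{B<\infty\}$. This is the inequality of Theorem~\ref{thE}.

For $g\in\G$, the density $\rho_\theta$ is an isotropic Gaussian, and
\begin{equation}\label{ellipse}
N(\theta)^2=\tau\cos^2(\theta-\theta_0)+\tau^{-1}\sin^2(\theta-\theta_0)
\end{equation}
for some $\tau\ge1$ and $\theta_0$. So equality holds on $\G$.

\subsection{The case of equality}
Suppose that $f$ gives equality.

\step{Step 1: normalization.}
The function $v\mapsto\exp(S(\text{law of }v_1x+v_2P)/d)$ is homogeneous of degree one on $\R^2$, and symmetries act on it through $SL_2(\R)$. By Lemma~\ref{santalo}, we may therefore assume that $S_\theta(f)=s_d$ for almost every $\theta$.

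\step{Step 2: $f\in\mathcal H^1$.}
Let $f^\zeta$ be the translate or the modulation of $f$ by $\zeta\in\R^d$. It has the same entropies as $f$. Set $u=(f+f^\zeta)/2$, $w=(f-f^\zeta)/2$ and $\sigma=|u_\theta|^2+|w_\theta|^2$. We claim that
$$
\Phi_0(u_\theta+w_\theta)+\Phi_0(u_\theta-w_\theta)\le2\Phi_0(u_\theta)+2|w_\theta|^2(\log\sigma+5).
$$
Indeed, $|u_\theta\pm w_\theta|^2=\sigma\pm t$ with $t^2\le4\sigma|w_\theta|^2$. The left-hand side is at most $2\sigma\log\sigma+2t^2/\sigma$, and convexity gives $\sigma\log\sigma\le\Phi_0(u_\theta)+|w_\theta|^2(\log\sigma+1)$.

We integrate this inequality; all positive parts are integrable by the Strichartz inequality. By \eqref{avgS}, we have $-\fint\int\Phi_0(u_\theta)\ge s_d\|u\|_2^2=s_d(1-\|w\|_2^2)$. Therefore
$$
\fint\int|w_\theta|^2\log(1/\sigma)\le(s_d+5)\|w\|_2^2 .
$$
Since $\log(1/\sigma)\ge s_d+6-C\sigma^{2/d}$, we deduce that
\begin{equation}\label{cpt}
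\|w\|_2^2\le C\fint\int\sigma^{2/d}|w_\theta|^2 .
\end{equation}

Suppose that $\|w\|_2/|\zeta|\to\infty$ along a sequence $\zeta\to0$. For Schwartz $\chi$ we have $|\langle w,\chi\rangle|\le C_\chi|\zeta|$, so $w/\|w\|_2\rightharpoonup0$. On the other hand, $\sigma^{2/d}\to\rho_\theta^{2/d}$ in $L^{1+d/2}$. By (C2), this contradicts \eqref{cpt}. Hence $\|f^\zeta-f\|_2\le C|\zeta|$, and $f\in\mathcal H^1$.

\step{Step 3: tensorization.}
Replacing $f$ by some $f_\theta$, we may assume that $S_0(f)=S_{\pi/2}(f)=s_d$. Define
$$
\Psi(x_1,x_2)=f\Big(\frac{x_1+x_2}{\sqrt2}\Big)\,G\Big(\frac{x_1-x_2}{\sqrt2}\Big),
$$
and let $\widetilde\Psi(p_1,x_2)$ be its Fourier transform in $x_1$. Denote by $(X_1,X_2)$, $(P_1,X_2)$ and $(P_1,P_2)$ random vectors with densities $|\Psi|^2$, $|\widetilde\Psi|^2$ and $|\widehat\Psi|^2$. The notation is consistent by Plancherel's theorem. The square roots of these densities and of their marginals lie in $\mathcal H^1$, so all entropies below are finite. By rotation invariance, $S(X_1,X_2)=S(P_1,P_2)=2s_d$.

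Apply \eqref{HB} to the normalized slices $\Psi(\cdot,x_2)$ and $\widetilde\Psi(p_1,\cdot)$, and integrate. This gives
$$
S(X_1|X_2)+S(P_1|X_2)\ge2s_d,\qquad S(X_2|P_1)+S(P_2|P_1)\ge2s_d .
$$
The sum of the two left-hand sides is $4s_d-2\big[S(P_1)+S(X_2)-S(P_1,X_2)\big]$. The bracket is a mutual information, so it vanishes. Thus $P_1$ and $X_2$ are independent.

\step{Step 4: conclusion.}
A change of variables gives $|\widetilde\Psi(p,y)|=c\,e^{-|y|^2}|Z(y-ip)|$, where
$$
Z(z)=\int f(x)e^{-|x|^2/2+\sqrt2\,x\cdot z}dx
$$
is entire. By independence, $\log|Z(y-ip)|$ is locally the sum of a function of $y$ and a function of $p$, wherever $Z\ne0$. Taking mixed derivatives, we see that the holomorphic functions $\partial_j\partial_k\log Z$ are real, hence constant. So $Z$ is the exponential of a quadratic polynomial with real quadratic part.

By Fourier inversion, $f=\exp(-\frac12x\cdot Qx+b\cdot x+c)$ with $Q$ real and positive definite. If the $\alpha_j$ are the eigenvalues of $Q$, then
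$$
S_{\pi/4}(f)=s_d+\frac12\sum_j\log\frac{\alpha_j+\alpha_j^{-1}}2 .
$$
For such an $f$ the entropy is continuous in $\theta$, so $S_{\pi/4}(f)=s_d$. Thus all $\alpha_j$ equal $1$, and $f\in\G$. \qed

\section{Ground states for an interval of exponents}

\begin{theo}\label{thA}
For every $d\ge1$ there are $r_d\in(2,2+4/d)$ and $c>0$ such that, for $2<r<r_d$ and $\|f\|_2=1$,
$$
J_r(f)\le1-c\,\dist(f,\G)^2 .
$$
\end{theo}

\subsection{Compactness}

\begin{prop}\label{glob}
Let $r_n\downarrow2$ and $\|f_n\|_2=1$, with $\liminf J_{r_n}(f_n)\ge1$. Then $\dist(f_n,\G)\to0$.
\end{prop}

\begin{proof}
It suffices to prove this along a subsequence. By \eqref{AB} and (C1), we may assume that $f_n\rightharpoonup\varphi\ne0$. Write $f_n=\varphi_n+w_n$, where $\varphi_n$ is the orthogonal projection of $f_n$ on $\C\varphi$. Then $\varphi_n\to\varphi$, $w_n\rightharpoonup0$, and $\mu_n=\|\varphi_n\|_2^2\to\mu\in(0,1]$. We write $A_n$, $B_n$, $\rho_{n,\theta}$ for the quantities attached to $f_n$ and $r_n$.

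\step{Step 1: uniform integrability.}
We claim that
\begin{equation}\label{UI}
\lim_{T\to\infty}\limsup_{n\to\infty}\fint_{\{B_n>T\}}A_n=0 .
\end{equation}
Fix a Schwartz function $\chi$ with $\langle\varphi,\chi\rangle\ne0$. For large $n$, the integral $\int|f_{n,\theta}||\chi_\theta|$ is bounded below, uniformly in $\theta$. The set $\{\rho_{n,\theta}>\Lambda\}$ contributes at most $\Lambda^{-1/2}\sup_\theta\|\chi_\theta\|_\infty$ to it. So there are $\Lambda$ and $c\in(0,1)$ such that $\{\rho_{n,\theta}\le\Lambda\}$ contains a set of $\rho_{n,\theta}$-mass $c$.

Jensen's inequality on the complement of that set gives
$$
A_n^{1/\kappa_n}\le c\,(\Lambda^{2/d})^{1/\kappa_n}+(1-c)\Big(\frac{B_n}{1-c}\Big)^{1/\kappa_n}.
$$
Where $B_n\ge\tau\Lambda^{2/d}$, it follows that $A_n\le(1-c)^{-1}B_n\,(1-c+c\tau^{-1/\kappa_n})^{\kappa_n}$. The last factor tends to $\tau^{-c}$ as $n\to\infty$, and $\fint B_n\le C$. This proves \eqref{UI}.

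\step{Step 2: no loss of mass.}
Fix $T$ and $L$. Since $\frac d2\log A_n\le\int\rho_{n,\theta}\lambda_{\eps_n}(\rho_{n,\theta})$, inequality \eqref{RS} with $\beta=2/d$ gives
\begin{equation}\label{AS}
-\tfrac d2\log A_n(\theta)\ge S^L_\theta(f_n)-C_L\eps_n-dT(\log L)^{-1/d}\qquad\text{on }\{B_n\le T\}.
\end{equation}
By (C2), $\fint\int|\varphi_{n,\theta}||w_{n,\theta}|\to0$. Remove from $\{B_n\le T\}$ a set of measure $o(1)$ so that $\int|\varphi_{n,\theta}||w_{n,\theta}|\to0$ uniformly on the remaining set $E_n$. On $E_n$, \eqref{BL} gives $S^L_\theta(f_n)=S^L_\theta(\varphi_n)+S^L_\theta(w_n)+o(1)$.

Apply Lemma~\ref{trunc} to $\varphi_n$ and to $w_n$, whose masses add up to $1$. For $\theta,\theta'\in E_n$ we obtain
$$
-\tfrac d2\log\big(A_n(\theta)A_n(\theta')\big)\ge2s_d+d\log|\sin(\theta-\theta')|+2\mathsf h(\mu_n)-2\omega,
$$
where $\omega=o(1)+dT(\log L)^{-1/d}+\delta_L$. Lemma~\ref{santalo} now yields
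$$
\pi e\fint_{E_n}A_n\le\exp\Big(-\frac2d\big(\mathsf h(\mu_n)-\omega\big)\Big).
$$
On the removed set, $A_n\le T$. Let $n\to\infty$, then $L\to\infty$, then $T\to\infty$, and use \eqref{UI}. We get $1\le e^{-2\mathsf h(\mu)/d}$. Since $\mu>0$, this forces $\mu=1$, so $f_n\to\varphi$ in $L^2$.

\step{Step 3: identification of the limit.}
Now $S^L_\theta(f_n)\to S^L_\theta(\varphi)$ uniformly in $\theta$. Moreover
$$
\exp\big(-\tfrac2dS^L_\theta(\varphi)\big)\le1+\int|\varphi_\theta|^{2+4/d}
$$
by Jensen's inequality, and the right-hand side is integrable in $\theta$. Taking the same three limits in \eqref{AS}, with dominated convergence, gives $\pi e\fint\exp(-\frac2dS_\theta(\varphi))\ge1$. By Theorem~\ref{thE}, $\varphi\in\G$.
\end{proof}

\subsection{Expansion near the Gaussian}
The next lemma will also be used in Section~\ref{secR}. In it, $G$ is the Gaussian of $\R^D$.

\begin{lemm}\label{local}
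Let $D\ge1$ and $\beta>0$, and let $\eps_n,\eta_n>0$ tend to $0$. Let $m_n$ be measures on $[0,\pi]\times\R^D$ whose densities with respect to $d\theta\,dx/\pi$ tend to $1$ locally uniformly. Let $g_n>0$ tend to $G$ uniformly. Let $V_n$ be unit vectors of $L^2(m_n)$, bounded in $L^{2+2\beta}(m_n)$. Assume that $V_n$ converges in $L^2_{loc}$ to $V=v_{k\theta}(x)$, where $k\in\{1,2\}$ and $v\in L^2(\R^D)$ is orthogonal to $G$ and to all $x_jG$. Set
$$
R_n=\Phi_{\eps_n}(g_n+\eta_nV_n)-\Phi_{\eps_n}(g_n)-\eta_n\Phi_{\eps_n}'(g_n)\re V_n .
$$
Then, along a subsequence, there are functions $\widetilde R_n\ge R_n$ such that
$$
|\widetilde R_n|\le C\big(|\eta_nV_n|^2+|\eta_nV_n|^{2+2\beta}\big),\qquad \limsup_{n\to\infty}\ \eta_n^{-2}\int\widetilde R_n\,dm_n\le\tfrac12-s_D .
$$
\end{lemm}

\begin{proof}
With $t=|z|^2$, we compute
$$
\tfrac12D^2\Phi_\eps(z)(w,w)=\big(\lambda_\eps(t)+t^\eps\big)|w|^2+2(1+\eps)t^{\eps-1}(\re\bar zw)^2\le\big(\lambda_\eps(t)+5t^\eps\big)|w|^2 .
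$$
Given $L>0$, we have $\lambda_\eps(t)+5t^\eps\le-L+C_Lt^\beta$ for all $t\geq0$, once $\eps$ is small. Define $\widetilde R_n=\max(R_n,-L|\eta_nV_n|^2)$. Taylor's formula gives
$$
0\le\eta_n^{-2}\widetilde R_n+L|V_n|^2\le C_L\big(g_n^{2\beta}|V_n|^2+\eta_n^{2\beta}|V_n|^{2+2\beta}\big).
$$
This proves the pointwise bound. After multiplication by the density of $m_n$, the right-hand side converges in $L^1$.

Along a subsequence $V_n\to V$ almost everywhere, and then
$$
\eta_n^{-2}R_n\to Q=(\log G^2+1)|V|^2+2(\re V)^2 .
$$
By dominated convergence,
$$
\lim\eta_n^{-2}\int\widetilde R_n\,dm_n=-L(1-\|v\|_2^2)+\fint\int\max(Q,-L|V|^2).
$$
If $\|v\|_2<1$, this tends to $-\infty$ as $L\to\infty$. If $\|v\|_2=1$, it decreases to $\fint\int Q$.

To compute this last integral, write $v=\sum_{j\ge2}v^j$ with $Hv^j=(2j+D)v^j$. Then $\fint\int V^2=0$ and $\fint\int|x|^2|V|^2=\sum(j+\frac D2)\|v^j\|_2^2$. Hence
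$$
\fint\int Q=\sum_{j\ge2}(2-j-s_D)\|v^j\|_2^2\le-s_D .
$$
In both cases a sufficiently large $L$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
If the theorem fails, there are $r_n\downarrow2$ and unit $f_n$ with $J_{r_n}(f_n)>1-\frac1n\dist(f_n,\G)^2$. By Proposition~\ref{glob}, $\dist(f_n,\G)\to0$. We drop the index $n$.

\step{Step 1: modulation.}
Gaussians whose parameters leave every compact set tend weakly to $0$. So there is a closest point to $f$ in $\G$, and by symmetry we may assume that it is $G$. Then
$$
f=\frac{G+\eta v}{\sqrt{1+\eta^2}},\qquad\|v\|_2=1,\qquad v\perp G,\ x_jG,\ |x|^2G,
$$
with $\dist(f,\G)\le\eta$ and $0<\eta\to0$. By (C2) and the Strichartz inequality, Lemma~\ref{local} applies along a subsequence, with $D=d$, $\beta=2/d$, $g_n=G$ and $V_n=v_\theta$.

\step{Step 2: expansion at fixed $\theta$.}
Recall that $|z|^r=|z|^2+\eps\Phi_\eps(z)$, and that $\int\Phi_\eps(G)\to-s_d$. Set $\Delta_\eps=\|G\|_r^r(1+\eta^2)^{1+\eps}$, which tends to $1$. Expanding $\Delta_\eps$ gives
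\begin{equation}\label{expand}
\frac{\|f_\theta\|_r^r}{\|G\|_r^r}=1+\frac\eps{\Delta_\eps}\Big(l(\theta)+\int R\,dx+(s_d-1+o(1))\eta^2\Big),
\end{equation}
where $l(\theta)=\eta\re\langle v_\theta,\Phi'_\eps(G)\rangle$ and the $o(1)$ does not depend on $\theta$.

We have $\fint l=0$, because $\Phi'_\eps(G)$ is even and $v\perp G$. Also $l=o(\eta)$ uniformly in $\theta$. Indeed, $\Phi'_\eps(G)$ converges in $L^2$ to a combination of $G$ and $|x|^2G$, and $v_\theta$ is orthogonal to both.

\step{Step 3: integration in $\theta$.}
Let $Y(\theta)$ be the parenthesis in \eqref{expand}, with $\widetilde R$ in place of $R$. Put $b(\theta)=\int|\eta v_\theta|^{2+4/d}$. Then
$$
\fint Y\le\big(-\tfrac12+o(1)\big)\eta^2,\qquad |Y|\le o(\eta)+Cb,\qquad \fint b=o(\eta^2).
$$
Let $y=2Y/(d\Delta_\eps)$. Where $b\le1$, the $\kappa$-th power of \eqref{expand} is at most $e^y\le1+y+Cy^2$. Where $b>1$, it is at most $CB(\theta)\le Cb$, by \eqref{AB}. In both cases it is at most $1+y+o(\eta^2)+Cb$. Therefore
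$$
J_r(f)\le1-\big(\tfrac1d-o(1)\big)\eta^2,
$$
which contradicts the choice of $f$.
\end{proof}

\subsection{Orbital stability}

\begin{coro}\label{corA}
Let $2<r<r_d$. The maximizers of $\E_r$ among unit functions form the set
$$
\mathcal O=\{e^{i\alpha}e^{ix\cdot\xi}G(x-x_0):\alpha\in\R,\ \xi,x_0\in\R^d\}.
$$
For every $\delta>0$ there is $\delta'>0$ such that any solution of \eqref{CR} with $\dist(u(0),\mathcal O)<\delta'$ satisfies $\dist(u(t),\mathcal O)<\delta$ for all $t$.
\end{coro}

\begin{proof}
By the conservation laws, it is enough to show that maximizing sequences approach $\mathcal O$. They approach $\G$, because $\E_r/\E_r(G)\le J_r^{1/\kappa}$. Since $\E_r$ is uniformly continuous on bounded sets, we may assume that they lie in $\G$. There $\E_r/\E_r(G)=\fint N^{-2/\kappa}$, with $N$ as in \eqref{ellipse} and $\fint N^{-2}=1$. As $\kappa>1$, this quantity is less than $1$ for $\tau>1$ and tends to $0$ as $\tau\to\infty$. Hence $\tau\to1$, and $\tau=1$ characterizes $\mathcal O$.
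\end{proof}

\section{The critical exponent in large dimension}\label{secC}

\begin{theo}\label{thC}
There is an absolute constant $C$ such that, for $d\ge8$, $2<r\le2+4/d$ and $\|f\|_2=1$,
$$
J_r(f)\le1+Cd^{-2/3}\log d .
$$
\end{theo}

\begin{proof}
Set $a_\theta=\pi e\,\rho_\theta^{2/d}$, $m(\theta)=\int a_\theta\rho_\theta$ and $\Theta=\fint m$. By \eqref{AB}, $J_r(f)\le\Theta$. It is enough to bound $\Theta$ when $f$ is a Schwartz function.

\step{Step 1: an analytic family.}
For $\re\zeta\ge1$ define
$$
E_\theta(\zeta)=e^{i\theta(H-d)/2}\big(a_\theta^{\zeta/2}f_\theta\big)\in L^2(\R^d).
$$
This is $\pi$-periodic in $\theta$. Let $E^k(\zeta)=\fint e^{-2ik\theta}E_\theta(\zeta)$ for $k\in\mathbb Z$, and set
$$
I(\zeta)=\sum_{k\in\mathbb Z}\omega_k(\zeta)\big\langle E^k(\zeta),E^k(\bar\zeta)\big\rangle,\qquad \omega_k(\zeta)=\prod_{j=1}^{|k|}\frac{2j-\zeta}{2j-2+\zeta}.
$$
For $\re\zeta\ge1$ we have $|\omega_k|\le1$. By Parseval's identity, $I$ is holomorphic, and it is continuous and bounded on each strip $1\le\re\zeta\le\sigma$. Moreover
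\begin{equation}\label{near}
|I(\zeta)|\le\fint\|E_\theta(\zeta)\|_2^2=\Theta\qquad\text{if }\re\zeta=1.
\end{equation}
Since $\omega_k(2)=0$ for $k\ne0$, we also have
\begin{equation}\label{mid}
I(2)=\|E^0(2)\|_2^2\ge|\langle E^0(2),f\rangle|^2=\Theta^2 .
\end{equation}

\step{Step 2: a distant line.}
For $\re\zeta>1$, the classical formula
$$
\fint|\sin\theta|^{\zeta-2}e^{2ik\theta}=c(\zeta)\,\omega_k(\zeta),\qquad c(\zeta)=\frac{\Gamma(\frac{\zeta-1}2)}{\sqrt\pi\,\Gamma(\frac\zeta2)},
$$
shows that
$$
I(\zeta)=\frac1{c(\zeta)}\fint\!\!\fint|\sin(\theta-\theta')|^{\zeta-2}\big\langle E_\theta(\zeta),E_{\theta'}(\bar\zeta)\big\rangle .
$$
Take $\gamma=d^{-1/3}$, $\frac1p=\frac12+\gamma$ and $\sigma=d\gamma+1+2\gamma$. Then $p(\frac12+\frac\sigma d)=1+\frac2d$, so for $\re\zeta=\sigma$,
$$
\|a_\theta^{\zeta/2}f_\theta\|_p=(\pi e)^{d\gamma/2}m(\theta)^{1/p}.
$$
The powers of $\pi e$ cancel in Lemma~\ref{beck}, and $d\gamma^3=1$. Thus
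$$
|I(\zeta)|\le\frac{e^2}{|c(\zeta)|}\fint\!\!\fint|\sin(\theta-\theta')|^{2\gamma-1}m(\theta)^{1/p}m(\theta')^{1/p}.
$$
Lieb's sharp Hardy--Littlewood--Sobolev inequality on the circle \cite{Lieb83} says that, at fixed $\fint m$, the double integral is largest for constant $m$. It is therefore at most $c(1+2\gamma)\Theta^{1+2\gamma}\le C\gamma^{-1}\Theta^{1+2\gamma}$. By Stirling's formula, $|c(\zeta)|^{-1}\le C|\zeta|^{1/2}$. Hence
\begin{equation}\label{far}
|I(\zeta)|\le C|\zeta|^{1/2}\gamma^{-1}\Theta^{1+2\gamma}\qquad\text{if }\re\zeta=\sigma .
\end{equation}

\step{Step 3: three lines.}
Apply the three lines theorem to $I(\zeta)e^{(\zeta-2)^2/\sigma^2}$, with $t=1/(\sigma-1)$. By \eqref{near}, \eqref{mid} and \eqref{far},
$$
\Theta^2\le\big(e^{1/\sigma^2}\Theta\big)^{1-t}\big(C\sigma^{1/2}\gamma^{-1}\Theta^{1+2\gamma}\big)^t .
$$
That is, $(1-2\gamma t)\log\Theta\le\sigma^{-2}+t\log(C\sigma^{1/2}/\gamma)$. Since $t\le d^{-2/3}\le\frac14$, the theorem follows.
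\end{proof}

\section{The critical exponent for radial functions}\label{secR}

\begin{theo}\label{thR}
There are $d_0$ and $c>0$ such that, for all $d\ge d_0$ and every radial $f$ with $\|f\|_2=1$,
$$
J_{2+4/d}(f)\le1-\frac cd\dist(f,\G)^2 .
$$
\end{theo}

At this exponent $J_r=\E_r/\E_r(G)$ is conserved by \eqref{CR}. So for $d\ge d_0$, radial solutions that start near $\G$ stay near $\G$ for all time.

Throughout this section $a=d/2\ge2$, $\eps=1/a$ and $r=2+2\eps$. The idea is that, as $a\to\infty$, the radial variable becomes a one-dimensional oscillator, and the problem reduces to Theorem~\ref{thE} in dimension one.

\subsection{The radial Hermite functions}
Put $z=|x|^2$ and $f(x)=(\Gamma(a)/\pi^a)^{1/2}z^{(1-a)/2}F(z)$. The map $f\mapsto F$ is unitary from radial functions onto $L^2(\R_+,dz)$. It sends the radial Hermite functions $h_k$, for which $(h_k)_\theta=e^{-2ik\theta}h_k$, to the Laguerre functions
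$$
u^a_k(z)=(-1)^k\Big(\frac{k!}{\Gamma(k+a)}\Big)^{1/2}z^{(a-1)/2}e^{-z/2}L_k^{(a-1)}(z).
$$
We refer to \cite{Sze} for the classical formulas on orthogonal polynomials used below. First,
\begin{equation}\label{lag}
\int(u^a_k)^2\,\frac{dz}z=\frac1{a-1},\qquad \int(u^a_k)^2(u^a_0)^2dz=4^{-k}\binom{2k}k\int(u_0^a)^4dz .
\end{equation}
The first identity follows from $L_k^{(a-1)}=\sum_{j\le k}L_j^{(a-2)}$; it is the equality case of the sharp smoothing estimate of \cite{Sim}. For the second, the Hardy--Hille formula gives
$$
\sum_kt^k(u_k^a)^2=\frac{t^{(1-a)/2}}{1-t}\,e^{-z\frac{1+t}{1-t}}\,I_{a-1}\Big(\frac{2z\sqrt t}{1-t}\Big).
$$
The integral $\int_0^\infty z^\nu e^{-pz}I_\nu(bz)dz$ is a constant multiple of $b^\nu(p^2-b^2)^{-\nu-1/2}$. So integration against $z^{a-1}e^{-z}$ gives a constant multiple of $(1-t)^{-1/2}$, as required.

Now set $z=a\,e^{y\sqrt{2/a}}$, and define on $[0,\pi]\times\R$
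$$
Wf(\theta,y)=\big(z\sqrt{2/a}\big)^{1/2}F_\theta(z),\qquad dm=\frac{a-1}z\,\frac{d\theta\,dy}\pi .
$$
This transform has three properties.

\begin{enumerate}[(W1)]
\item By \eqref{lag}, $W$ is an isometry into $L^2(m)$. Since $\eps=1/a$, a change of variables shows that $J_r(f)=\int|Wf|^rdm\big/\int|Wh_0|^rdm$. By Stirling's formula,
$$
\int|Wh_0|^rdm=(a-1)(2/a)^{\eps/2}\Gamma(a)^{-\eps}(1+\eps)^{-a}=1-\eps s_1+O(\eps^2).
$$
\item The distribution of $|Wf|$ under $m$ is invariant under the $SL_2(\R)$ symmetries. Indeed, with $v=e_\theta/\sqrt z$, the function $|Wf|^2$ is a constant times the density at $1$ of $|v_1x+v_2P|^2$, and $dm$ is a constant times $dv$.
\item As $a\to\infty$, the density of $m$ tends to $1$ locally uniformly. By the classical limit from Laguerre to Hermite polynomials, $Wh_k\to e^{-2ik\theta}H_k(y)$ locally uniformly, where $H_k$ is the $k$-th normalized Hermite function on $\R$. For $k=0$ the convergence is uniform, since $Wh_0$ is unimodal.

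Suppose that $a_n\to\infty$ and that the coefficients of $f_n$ in the basis $(h_k)$ converge weakly in $\ell^2$ to $(c_k)$. Let $\varphi=\sum c_kH_k$. Then $Wf_n\to\varphi_{2\theta}(y)$ in $L^2_{loc}$. Indeed, by \eqref{lag}, the modes $k>K$ contribute $O(K^{-1/2})$ to $\int|Wf_n|^2|Wh_0|^2dm$, uniformly in $n$.
\end{enumerate}

\subsection{A quartic estimate, uniform in the dimension}

\begin{lemm}\label{quartic}
For every radial unit $f$, we have $\int|Wf|^4dm\le C$. For each $\delta>0$ there are $K$ and $\delta'>0$, independent of $d$, with the following property: if $\int|Wf|^4dm\ge\delta$, then $|\langle f,gh_k\rangle|\ge\delta'$ for some $k\le K$ and some $SL_2(\R)$ symmetry $g$.
\end{lemm}

\begin{proof}
We expand $F(z_1)F(z_2)$ in hyperspherical coordinates $Z=z_1+z_2$ and $s=(z_1-z_2)/Z$. Let $p_j$ be the orthonormal polynomials for the weight $(1-s^2)^{a-1}$. The functions
$$
(2/Z)^{1/2}\,u_k^{2a+2j}(Z)\,(1-s^2)^{(a-1)/2}p_j(s),\qquad j,k\ge0,
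$$
form an orthonormal basis of $L^2(\R_+^2)$, on which the flow acts by $e^{-2i(j+k)\theta}$. Let $\Pi_j$ be the projection on those with a given $j$.

The function $u=u_k^b$ solves
$$
(Zu')'+\Big(k+\frac b2-\frac Z4-\frac{(b-1)^2}{4Z}\Big)u=0 .
$$
So the functions $u_k^{2a+2j}$ with a fixed value of $j+k$ are orthogonal for the measure $dZ/Z$. Restricting to $s=0$ and using \eqref{lag}, we obtain
$$
\fint\int|F_\theta|^4dz=\sum_j\frac{p_j(0)^2}{2a+2j-1}\,\|\Pi_j(f\otimes f)\|_2^2 .
$$
Inserting the values at $0$ of the Gegenbauer polynomials gives
\begin{equation}\label{L4}
\frac{\int|Wf|^4dm}{\int|Wh_0|^4dm}=\sum_{i\ge0}4^{-i}\binom{2i}i\frac{(a-\frac12)_i}{(a)_i}\,\|\Pi_{2i}(f\otimes f)\|_2^2,
\end{equation}
where $(a)_i$ is the rising factorial. The denominator is bounded, since $Wh_0$ is uniformly bounded. The $i$-th coefficient is at most $(1+i)^{-1/2}$. This proves the first claim. It also shows that, under the hypothesis of the second claim, $\|\Pi_j(f\otimes f)\|_2$ is bounded below for some $j\le K(\delta)$.

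The radial functions and the range of $\Pi_j$ carry projective discrete series representations of $SL_2(\R)$. For a suitable Haar measure, their formal degrees are $a-1$ and $2a+2j-1$ \cite{Bar}. In other words, $\int|\langle\psi,g\chi\rangle|^2dg$ equals $\|\psi\|^2\|\chi\|^2$ divided by the degree. The range of $\Pi_j$ contains a unit vector $\chi$ in the span of the $h_k\otimes h_l$ with $k+l=j$. By the Cauchy--Schwarz inequality,
\begin{align*}
\|\Pi_j(f\otimes f)\|_2^2&=(2a+2j-1)\int|\langle f\otimes f,g\chi\rangle|^2dg\\
&\le(2a+2j-1)\sum_{k+l=j}\int|\langle f,gh_k\rangle|^2|\langle f,gh_l\rangle|^2dg\\
&\le\frac{(j+1)(2a+2j-1)}{a-1}\,\sup_{g,\,k\le j}|\langle f,gh_k\rangle|^2 .
\end{align*}
The last prefactor is bounded uniformly for $a\ge2$ and $j\le K$.
\end{proof}

\subsection{Compactness}
Let $\G_{rad}$ be the set of radial elements of $\G$.

\begin{prop}\label{globR}
Let $d_n\to\infty$, and let $f_n$ be radial unit functions on $\R^{d_n}$ with $J_{2+4/d_n}(f_n)\ge1-o(1/d_n)$. Then $\dist(f_n,\G_{rad})\to0$.
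\end{prop}

\begin{proof}
Put $\mathcal S^L(f)=\int F_L(|Wf|^2)dm$. By (W1), Lemma~\ref{quartic} and \eqref{RS} with $\beta=1$, any sequence as in the statement satisfies
\begin{equation}\label{almost}
\limsup_{L\to\infty}\limsup_{n\to\infty}\mathcal S^L(f_n)\le s_1 .
\end{equation}

\step{Step 1: the limiting infimum.}
For $0<\mu\le1$ and $10\le L'\le L+\log\mu$, the definition of $\ell_L$ gives $\ell_L(\mu t)\ge\ell_{L'}(t)-\log\mu-t/\log L'$. Hence, for a unit $f$,
\begin{equation}\label{scal}
\mathcal S^L(\sqrt\mu f)\ge\mu\big(\mathcal S^{L'}(f)-\log\mu\big)-C/\log L' .
\end{equation}
Let $c_L=\liminf_{d\to\infty}\inf_{\|f\|_2=1}\mathcal S^L(f)$. These numbers are bounded below, since $\ell_L(t)\ge-t$. By \eqref{scal} with $\mu=1$, they have a limit $c_*$ as $L\to\infty$. By \eqref{almost} applied to $h_0$, we have $c_*\le s_1$.

Call a sequence of radial unit functions, with $d_n\to\infty$, \emph{minimizing} if
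$$
\limsup_{L\to\infty}\limsup_{n\to\infty}\mathcal S^L(f_n)\le c_* .
$$
Such sequences exist, by a diagonal choice and \eqref{scal}.

\step{Step 2: minimizing sequences.}
Let $f_n$ be minimizing. Since $\ell_L(t)\ge L-C_Lt$, the integrals $\int|Wf_n|^4dm$ stay away from $0$. By Lemma~\ref{quartic} and (W2), we may assume that the coefficients of $f_n$ converge weakly in $\ell^2$ to $(c_k)\ne0$. Set
$$
\varphi=\sum c_kH_k,\qquad\mu=\|\varphi\|_2^2,\qquad\varphi_n=\sum c_kh_k,\qquad w_n=f_n-\varphi_n .
$$
Then $\|w_n\|_2^2\to1-\mu$. By (W3), $W\varphi_n\to\varphi_{2\theta}$ and $Ww_n\to0$ in $L^2_{loc}$. Since $\|W\varphi_n\|_{L^2(m)}=\|\varphi\|_2$, the measures $|W\varphi_n|^2dm$ are tight. So \eqref{BL} gives, for fixed $L$,
$$
\mathcal S^L(f_n)=\fint S^L_\theta(\varphi)+\mathcal S^L(w_n)+o(1).
$$
If $\mu=1$, then $\mathcal S^L(w_n)\to0$. Otherwise we bound this term from below by \eqref{scal}, with $L'=L/2$. Letting $n\to\infty$ and then $L\to\infty$, we find in both cases
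$$
c_*\ge\mu\fint S_\theta(\varphi/\sqrt\mu)+(1-\mu)c_*+\mathsf h(\mu).
$$
By \eqref{avgS} in dimension one, the average on the right is at least $s_1\ge c_*$. Therefore $\mu=1$ and $c_*=s_1=\fint S_\theta(\varphi)$.

Equality in \eqref{avgS} forces equality both in Theorem~\ref{thE} and in Jensen's inequality. So $\varphi$ is a Gaussian with $\tau=1$ in \eqref{ellipse}. Up to a phase, its coefficients are $c_k=e^{-|\zeta|^2/2}\zeta^k/\sqrt{k!}$ for some $\zeta\in\C$.

The set $\G_{rad}$ contains the functions with coefficients
$$
(1-|p|^2)^{a/2}\big((a)_k/k!\big)^{1/2}p^k,\qquad|p|<1.
$$
For $p=\zeta/\sqrt a$, these converge in $\ell^2$ to $(c_k)$. Hence $\dist(f_n,\G_{rad})\to0$ along a subsequence, and so along the whole sequence.

\step{Step 3: conclusion.}
We have shown that $c_*=s_1$. By \eqref{almost}, the sequence in the statement is minimizing, and Step 2 applies to it.
\end{proof}

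\begin{proof}[Proof of Theorem~\ref{thR}]
If the theorem fails, there are $d_n\to\infty$ and radial unit $f_n$ with
$$
J_{2+4/d_n}(f_n)>1-\frac1{nd_n}\dist(f_n,\G)^2 .
$$
By Proposition~\ref{globR}, $\dist(f_n,\G_{rad})\to0$. Move a closest point of $\G_{rad}$ to $h_0$ by a symmetry, and drop the index $n$. Then
$$
f=\frac{h_0+\eta v}{\sqrt{1+\eta^2}},\qquad\|v\|_2=1,\qquad v\perp h_0,h_1,\qquad\dist(f,\G)\le\eta,\qquad0<\eta\to0 .
$$
By (W3) and Lemma~\ref{quartic}, Lemma~\ref{local} applies along a subsequence, with $D=1$, $\beta=1$, $g_n=Wh_0$ and $V_n=Wv$.

We expand as in \eqref{expand}, now integrating with respect to $m$. The linear term vanishes because $Wv$ has mean zero in $\theta$, and $\int\Phi_\eps(Wh_0)dm\to-s_1$ by (W1). We obtain
$$
J_r(f)=1+\eps(1+o(1))\Big(\int R\,dm+(s_1-1+o(1))\eta^2\Big)\le1-\frac{1-o(1)}d\,\eta^2 .
$$
This contradicts the choice of $f$.
\end{proof}

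\end{document}
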